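\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\eps{\varepsilon}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\fn{\mathfrak{n}}
\newcommand\CC{\mathcal{C}}
\newcommand\CM{\mathcal{M}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Inverse Littlewood--Offord theorems for products of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A product of independent random matrices that has few possible values must have a large atom. We prove a converse, valid however small the atom is. Let $A_1,\dots,A_n\in GL_m(\C)$. If $A_1^{\pm1}\cdots A_n^{\pm1}$ takes some value with probability at least $e^{-k}$, then it takes at most $\exp(k^{3+o(1)})$ values, uniformly in $n$ and the $A_i$. The exponent $3$ is optimal, and the bound $\exp(O(k^3))$ would imply Lehmer's conjecture. Over an arbitrary field we obtain $\exp(k^{O(1)})$.
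\end{abstract}

\maketitle

\section{Introduction}

Littlewood and Offord \cite{LO} asked how often a random sum $\pm a_1\pm\dots\pm a_n$ of non-zero numbers can hit one point. Erd\H os \cite{Er} showed that the probability is $O(n^{-1/2})$. For most sequences it is far smaller, and the inverse theorems of Tao and Vu \cite{TaV} and Nguyen and Vu \cite{NV} explain why: concentration of size $n^{-O(1)}$ occurs only when most of the $a_i$ lie in a small progression, so that their sums have few possible values.

Tiep and Vu \cite{TV} raised the corresponding problem for matrices. Let $V=(X_1,\dots,X_n)$ be a sequence of independent random elements of a group $G$. We call $V$ \emph{$\alpha$-balanced} if every $X_i$ takes each of its values with probability at least $\alpha>0$. The model of \cite{TV}, where $X_i$ is $A_i$ or $A_i^{-1}$ with equal probability, is $1/2$-balanced. Set
$$\rho_V:=\max_{B\in G}\P(X_1\cdots X_n=B),\qquad R_V:=\#\{B\in G:\P(X_1\cdots X_n=B)>0\}.$$

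\begin{theorem}[Tiep--Vu]
If $X_i=A_i^{\pm1}$, where the $A_i\in GL_m(\C)$ have order at least $s$, then $\rho_V\le141\max\{s^{-1},n^{-1/2}\}$.
\end{theorem}

Ju\v skevi\v cius and \v Semetulskis \cite{JS} found optimal bounds of this type in all groups. Less is known about the inverse problem. Tao \cite{Ta} treated identically distributed symmetric steps under a polynomial growth hypothesis. Nguyen \cite{Ng} showed that if $\rho_V\ge n^{-O(1)}$, then a long stretch of the sequence is controlled by a coset nilprogression. At the other extreme, Becker and Breuillard \cite{BB} proved that $\rho_V$ is exponentially small when the individual steps are not concentrated on cosets of virtually solvable subgroups.

The pigeonhole principle gives $\rho_V\ge1/R_V$. Our aim is to reverse this inequality for all values of $\rho_V$, with no hypothesis on the matrices. For sums of real numbers this form of the inverse problem was introduced by Nederlof, Pawlewicz, Swennenhuis and W\k{e}grzycki \cite{NPSW}. In that setting Jain, Sah and Sawhney \cite{JSS} proved $\log R_V=O(\sqrt{n\log(1/\rho_V)})$. Two examples, both with $X_i=A_i^{\pm1}$, show what to expect for matrices.

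\vskip2mm
{\it Example 1.} If all the $A_i$ equal one matrix of infinite order, then $R_V=n+1$ has order $\rho_V^{-2}$. If the $A_i$ freely generate a free group, then $R_V=2^n=\rho_V^{-1}$.

\vskip2mm
{\it Example 2.} Let $n=2h$ and
$$A_{2i-1}=\begin{bmatrix}\lambda&0\\0&1\end{bmatrix},\quad A_{2i}=\begin{bmatrix}1&1\\0&1\end{bmatrix},\quad\text{so that}\quad X_1\cdots X_n=\begin{bmatrix}\lambda^{S_h}&\sum_{i=1}^h\pm\lambda^{S_i}\\0&1\end{bmatrix},$$
where $(S_i)$ is a simple random walk on $\Z$. Take $\lambda=2$. The path $S_i=i$ shows that $R_V\ge2^h$. With probability $e^{-O(1+h/r^2)}$ the walk stays in $[-r,r]$, and on this event the product has at most $(2r+1)(2h4^r+1)$ values. Taking $r=\lceil h^{1/3}\rceil$ gives $\rho_V\ge e^{-O(n^{1/3})}$. This mechanism is classical for homogeneous walks; see \cite{Al}.

\vskip2mm
Thus $\log R_V$ can be as large as the cube of $\log(1/\rho_V)$. Our main result says that, up to a logarithmic factor, nothing worse can happen.

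\begin{theorem}\label{main}
Let $V$ be an $\alpha$-balanced sequence in $GL_m(\C)$, of any length, and suppose that $\rho_V\ge e^{-k}$ with $k\ge2$. Then
$$R_V\le\exp\big(Ck^3(\log k)^{12}\big),$$
where $C$ depends only on $m$ and $\alpha$.
\end{theorem}

Read as an anti-concentration inequality, the theorem gives
$$R_V^{-1}\le\rho_V\le\exp\big(-(\log R_V)^{1/3-o(1)}\big)\qquad\text{as }R_V\to\infty.$$
This may be compared with Varopoulos's bound $\exp(-cn^{1/3})$ for a fixed symmetric walk on a group of exponential growth \cite{VSC}. In Theorem \ref{main} the steps may all be different, they need not be symmetric, and the constants do not depend on them.

A version with a weaker exponent holds over every field. In particular it holds in $GL_m(p)$ with no condition on the prime $p$.

\begin{theorem}\label{fields}
Let $\F$ be any field, let $V$ be an $\alpha$-balanced sequence in $GL_m(\F)$, and suppose that $\rho_V\ge e^{-k}$ with $k\ge2$. Then $R_V\le\exp(k^{C})$, where $C$ depends only on $m$ and $\alpha$.
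\end{theorem}

The proof also gives structural information. For an interval $I$ of indices, let $G_I$ be the group generated by the elements $ab^{-1}$, where $a,b$ are values of $\prod_{i\in I}X_i$.

\begin{theorem}\label{blocks}
Let $X_i=A_i^{\pm1}$ with $A_i\in GL_m(\C)$, and suppose that $\rho_V\ge e^{-k}$ with $k\ge2$. Then $\{1,\dots,n\}$ can be partitioned into
\begin{itemize}
\item[(i)] $O_m(k)$ intervals $I$ with $G_I$ virtually solvable, and also into
\item[(ii)] $O_m(k^3(\log k)^{14})$ intervals $I$ with $G_I$ virtually nilpotent.
\end{itemize}
\end{theorem}

The powers of $k$ are optimal, since the free case of Example 1 needs $n$ intervals in (i) and Example 2 needs $n$ intervals in (ii). The logarithms are tied to Lehmer's conjecture, which asserts that Mahler measures of algebraic numbers do not accumulate at $1$.

\begin{theorem}\label{lehmer}
Theorem \ref{blocks}(ii) holds for all $m$ without the logarithmic factor if and only if Lehmer's conjecture is true. If Theorem \ref{main} holds without the logarithmic factor for $m=2$ and $\alpha=1/2$, then Lehmer's conjecture is true.
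\end{theorem}

\begin{remark}
We have not optimized the powers of $\log k$, and we do not know the best exponent in Theorem \ref{fields}. Theorem \ref{blocks}(i) is a quick consequence of Breuillard's strong Tits alternative and is close to the inequality of \cite{BB}. Theorem \ref{lehmer} rests on the link between Lehmer's conjecture and growth found in \cite{Br1,BV}. The main work lies in Theorems \ref{main} and \ref{fields}.
\end{remark}

The hypothesis on $\rho_V$ concerns one value of the product, while the conclusion concerns all of them. In Section \ref{sec:vectors} we cut time into windows on which the law of the partial product changes little, up to translation. Section \ref{sec:nil} bounds the number of products in a nilpotent group independently of their length. Section \ref{sec:sol} shows that the elements which almost fix one of these laws generate a virtually nilpotent group with controlled growth. Section \ref{sec:finite} gives a substitute over finite fields. The theorems are proved in Section \ref{sec:proof}.

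\vskip2mm
{\bf Notation.} Implied constants, and the positive constants $c$, depend only on $m$ and $\alpha$. Increasing $k$, we assume throughout that it is an integer, large in terms of $m$ and $\alpha$. We write $\ell=\lceil\log_2k\rceil$. A \emph{symmetric} set contains the identity and is closed under inversion. The $M$-fold product set of $S$ is $S^M$. In additive notation, $MQ$ is the $M$-fold sumset and $\lambda\cdot Q$ is the dilate. We put $[a,b]=aba^{-1}b^{-1}$ for group elements. We use Schreier's lemma in the following form. If $S$ is symmetric and $H$ has index at most $w$ in $\langle S\rangle$, then every coset of $H$ meets $S^{w-1}$, and $S^{2w}\cap H$ generates $H$.

\section{Almost invariant vectors}\label{sec:vectors}

Let $V$ be an $\alpha$-balanced sequence in a group $G$, with $\rho_V\ge e^{-k}$. As in \cite{Ta,Ng}, we measure a group element by how far it moves the law of the walk. The group acts unitarily on the right on square-summable functions, by $(ug)(x)=u(xg^{-1})$. For $0\le t\le n$ let $\mu_t$ be the law of $X_1\cdots X_t$, and set
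$$u_t=\frac{\mu_t}{\|\mu_t\|_2},\qquad\theta_t=\frac2\alpha\log\frac1{\|\mu_t\|_2}.$$
For $s\le t$ we have $\mu_t=\E(\mu_sX_{s+1}\cdots X_t)$. Also $\|\mu_n\|_2\ge\rho_V$. Hence
$$0=\theta_0\le\dots\le\theta_n\le2k/\alpha,\qquad\|u_t\|_1\le e^k.$$
Define
$$D_\delta(s,t)=\{g\in G:\|u_sg-u_t\|_2\le\delta\},\qquad T_\delta(s)=D_\delta(s,s).$$
We will constantly use that $D_\delta(s,t)^{-1}=D_\delta(t,s)$ and $D_\delta(s,t)D_{\delta'}(t,t')\subset D_{\delta+\delta'}(s,t')$.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] If $s\le t$ and $\theta_t-\theta_s\le\delta^2$, then $D_\delta(s,t)$ is non-empty. If moreover $t=s+1$, it contains every value of $X_t$.
\item[(ii)] $|T_1(s)|\le2e^{2k}$ for all $s$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from
$$\E\|u_sX_{s+1}\cdots X_t-u_t\|_2^2=2-2\frac{\|\mu_t\|_2}{\|\mu_s\|_2}\le\alpha(\theta_t-\theta_s).$$
For (ii), each $g\in T_1(s)$ has $\langle u_sg,u_s\rangle\ge1/2$, while $\sum_g\langle u_sg,u_s\rangle=\|u_s\|_1^2\le e^{2k}$.
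\end{proof}

Let $\delta\le1$ be a power of $2$. A \emph{$\delta$-window} is a non-empty set of the form
$$\{t:i\delta^2\le\theta_t<(i+1)\delta^2\},\qquad i\in\Z.$$
The $\delta$-windows partition $\{0,\dots,n\}$ into $O(k\delta^{-2})$ intervals. For $\delta'\le\delta$, each of them is a union of at most $(\delta/\delta')^2$ $\delta'$-windows. The \emph{start} of a window $[s,t]$ is $s$, and the product \emph{across} it is $X_{s+1}\cdots X_t$. The whole product consists of the products across the windows, separated by single steps.

\begin{lemma}\label{lift}
Let $s\le t$ lie in one $\delta$-window, let $y\in D_\delta(s,t)$, and put $B=T_{3\delta}(s)$. Then every value of $X_{s+1}\cdots X_t$ lies in $\langle B\rangle y$. If $H\le G$ satisfies $[\langle B\rangle:\langle B\rangle\cap H]\le w$, then every value lies in $HD_{3w\delta}(s,t)$.
\end{lemma}

\begin{proof}
We may assume $s<t$. Choose $y_i\in D_\delta(s,i)$ for $s\le i\le t$, with $y_s=1$ and $y_t=y$. Every value of $y_{i-1}X_iy_i^{-1}$ lies in $B$, and multiplying these gives the first claim. The second follows from $\langle B\rangle\subset HB^{w-1}$.
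\end{proof}

Call a subset $S$ of a group \emph{$h$-dependent} if for all $g_1,\dots,g_h\in S$ there are signs $\sigma_1,\dots,\sigma_h$ and distinct sets $J,J'\subset\{1,\dots,h\}$ with
$$\prod_{i\in J}g_i^{\sigma_i}=\prod_{i\in J'}g_i^{\sigma_i},$$
each product being taken in a suitable order. By the pigeonhole principle, a symmetric set with $|S^h|<2^h$ is $h$-dependent. The next lemma gives dependence without such a growth bound. It is a non-commutative relative of the bounds for dissociated sets of popular differences \cite{SY}.

\begin{lemma}\label{dep}
The set $T_{1/4}(s)$ is $100k$-dependent.
\end{lemma}

\begin{proof}
Let $h=100k$, $u=u_s$ and $g_1,\dots,g_h\in T_{1/4}(s)$. Put $\Omega_\tau=\{x:u(x)^2>\tau\}$ and $\tau_0=e^{-2k}/4$. Then
$$\int_{\tau_0}^\infty|\Omega_\tau|\,d\tau\ge1-\sqrt{\tau_0}\|u\|_1\ge\frac12,\qquad\int_0^\infty|\Omega_\tau g_i\triangle\Omega_\tau|\,d\tau=\|(ug_i)^2-u^2\|_1\le\frac12.$$
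So for some $\tau\ge\tau_0$, the set $\Omega=\Omega_\tau$ is non-empty and satisfies $\sum_i|\Omega g_i\triangle\Omega|\le h|\Omega|$. Note that $|\Omega|\le4e^{2k}$.

Join $x$ to $xg_i$ by an edge labelled $i$ whenever both lie in $\Omega$. There are at least $h|\Omega|/2$ edges. Repeatedly deleting vertices that meet fewer than $h/2$ edges therefore leaves a non-empty graph. In it, every vertex meets edges with at least $h/4=25k$ different labels.

From a fixed vertex of this graph there are at least $(22k)^{3k}$ walks of length $3k$ with distinct labels, where an edge may be traversed in either direction. Each walk determines a set of $3k$ labels with signs, and at least $(22k)^{3k}/(3k)!\ge6^{3k}$ signed sets arise. By averaging, some $\sigma\in\{\pm1\}^h$ agrees with at least $3^{3k}$ of them. As $3^{3k}>|\Omega|$, two of these signed sets come from walks with the same endpoint. This is the required relation.
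\end{proof}

\section{Counting in nilpotent groups}\label{sec:nil}

Let $U$ be the group of upper unitriangular matrices in $GL_m(\C)$. For $g_i=\exp z_i\in U$, the Baker--Campbell--Hausdorff formula reads
\begin{equation}\label{bch}
\log(g_1\cdots g_M)=\sum_iz_i+\sum_{2\le q<m}\ \sum_{i_1,\dots,i_q}b_{i_1\dots i_q}[z_{i_1},[\dots,[z_{i_{q-1}},z_{i_q}]\dots]].
\end{equation}
The coefficients are rational and depend only on the order pattern of the indices. They are therefore bounded and have a common denominator $\beta=O(1)$, independently of $M$.

For a symmetric set $S\subset U$, let $L(S)$ be the set of all Lie monomials, of degree at least one, in the elements of $\log S$. This is a symmetric subset of an additive group. An \emph{$h$-progression} is a subset of a complex vector space of the form
$$P=\Big\{\sum_{i=1}^qa_iv_i:a_i\in\Z,\ |a_i|\le h^{O(1)}\Big\},\qquad q=O(h),$$
where $h\ge2$. Its $\Q$-span has dimension $O(h)$, and $|MP|\le(hM)^{O(h)}$ for all $M\ge1$.

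\begin{lemma}\label{lie}
If $S\subset U$ is symmetric and $S^{4^m}$ is $h$-dependent, then $L(S)$ lies in an $h$-progression.
\end{lemma}

\begin{proof}
Let $L_q$ be the set of monomials of degree at least $q$. We prove the claim for $L_q$ by downward induction, starting from $L_m=\{0\}$.

A monomial $z$ of degree $q$ has a corresponding group commutator $g_z\in S^{4^m}$. The difference $\log g_z-z$ is a combination of boundedly many elements of $L_{q+1}$, with rational coefficients of bounded height. Given monomials $z_1,\dots,z_h$ of degree $q$, apply \eqref{bch} to a relation among the $g_{z_i}$. We get
\begin{equation}\label{rel}
\sum_i\eps_iz_i\in P\quad\text{for some non-zero vector }(\eps_i)\text{ with entries in }\{0,\pm1\}.
\end{equation}
Here $P=b^{-1}\cdot(ML_{q+1})$ for fixed integers $b=O(1)$ and $M=h^{O(1)}$.

Take a maximal list of monomials of degree $q$ for which \eqref{rel} fails. It has fewer than $h$ members. By maximality, every monomial of degree $q$ is a $\{0,\pm1\}$-combination of its members plus an element of $P$. By induction $P$ lies in an $h$-progression, and hence so does $L_q$.
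\end{proof}

The next lemma is what makes our bounds independent of $n$: its conclusion does not involve $N$. The first step of its proof is the argument of Eisenbrand and Shmonin \cite{ES}.

\begin{lemma}\label{long}
Let $Q$ be a symmetric subset of an abelian group with $|MQ|\le(kM)^h$ for all $M\ge1$, where $h\le k^2$. Let $N\ge2$ and $A\ge1$ be integers, and let
$$Z=\{z:az\in Q\text{ for }0\le a\le N\}.$$
Then sums of at most $N^A$ elements of $Z$ take at most $k^{4h(A+1)}$ values. If $N\ge|Q|$, then sums of arbitrarily many elements of $Z$ take at most $k^{4h}$ values.
\end{lemma}

\begin{proof}
Write a given sum as $\sum_{i=1}^qa_iz_i$ with $z_i\in Z$, $a_i\ge1$, $\sum a_i\le N^A$ and $q$ minimal. Suppose that $\sum_Jz_i=\sum_{J'}z_i$ for distinct sets $J,J'$. We may take them disjoint, with $|J|\ge|J'|$. Subtracting $\min_Ja_i$ from the coefficients in $J$ and adding it to those in $J'$ reduces $q$ without increasing $\sum a_i$. This contradicts minimality.

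Hence $2^q\le|qQ|\le(kq)^h$, and so $q\le k^3$. Expanding each $a_i$ in base $N$ shows that the sum lies in $\sum_{j=0}^AN^j\cdot(k^3Q)$. This set has at most $k^{4h(A+1)}$ elements.

If $N\ge|Q|$, each $z\in Z$ has order at most $N$, so all its multiples lie in $Q$. The same reduction then puts every sum in $k^3Q$.
\end{proof}

\begin{proposition}\label{count}
Let $S\subset(\C^\times)^m\times U$ be symmetric, with $|S^M|\le(kM)^{O(k)}$ for all $M\ge1$. Let $N_0\ge2$ be an integer, put $N_j=N_0^{2^j}$, and suppose that $N_{j_*}\ge|S|$ for some $j_*=O(\ell)$. Consider products, of any length, in which each factor is assigned a level $j\in\{0,\dots,j_*\}$ so that
\begin{itemize}
\item[(a)] a factor $f$ of level $j$ satisfies $f^a\in S$ for $|a|\le N_j$;
\item[(b)] for $j<j_*$ there are at most $N_j^8$ factors of level $j$.
\end{itemize}
These products take at most $\exp(O(k\ell^3))$ values.
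\end{proposition}

\begin{proof}
We count the two coordinates separately. In $(\C^\times)^m$, group the factors by level and apply Lemma \ref{long} to the projection of $S$. Each level gives $\exp(O(k\ell))$ possibilities.

Let $S'$ be the projection of $S$ to $U$. Factors of level $j_*$ have finite order, so they project to the identity. The growth hypothesis makes $(S')^{4^m}$ $h$-dependent for some $h=O(k\ell)$. By Lemma \ref{lie}, the set $Q=L(S')$ satisfies $|MQ|\le(kM)^{O(k\ell)}$.

By \eqref{bch}, $\beta$ times the logarithm of the projected product is a sum of signed Lie monomials in the logarithms of the factors. Group these monomials by the highest level $j<j_*$ occurring in them. By (b), group $j$ has $N_j^{O(1)}$ terms. Each term $z$ satisfies $az\in Q$ for $0\le a\le N_j$, as we see by replacing one occurrence of a level $j$ factor $f$ by $f^a$. By Lemma \ref{long}, each of the $O(\ell)$ groups has $\exp(O(k\ell^2))$ possible sums.
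\end{proof}

\section{Solvable groups}\label{sec:sol}

We need three known results.

\begin{theorem}[{Breuillard \cite[Theorem 1.1]{Br2}}]\label{tits}
There is $N(m)$ such that, for every finite symmetric $S\subset GL_m(\C)$, either $\langle S\rangle$ is virtually solvable or $S^{N(m)}$ contains two elements that freely generate a free group.
\end{theorem}

\begin{theorem}[{Mal'cev, Platonov; see \cite[3.6 and 10.11]{We}}]\label{malcev}
A solvable subgroup of $GL_m$ over an algebraically closed field has a triangularizable normal subgroup of index $O_m(1)$. Over $\C$, the same holds for virtually solvable subgroups.
\end{theorem}

Let $\CM(\lambda)$ be the Mahler measure of an algebraic number $\lambda$. Let $\Sigma_r(\lambda)$ be the set of sums $\sum_{0\le a<r}\eps_a\lambda^a$ with $\eps_a\in\{0,1\}$.

\begin{theorem}[Breuillard--Varj\'u, Dobrowolski]\label{bv}
For every algebraic $\lambda\ne0$ and every $r\ge1$,
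$$\log|\Sigma_r(\lambda)|\ge cr\min\{1,\log\CM(\lambda)\}.$$
If $\lambda$ has degree $d$ and is not a root of unity, then $\log\CM(\lambda)\ge c(\log3d)^{-3}$. The constants are absolute.
\end{theorem}

The second assertion is from \cite{Do}. The first is proved in \cite[Theorem 5]{BV} for the entropy rate of $\sum\pm\lambda^a$. The entropy of this sum is subadditive in $r$, so the bound holds for each $r$.

Return to the setting of Section \ref{sec:vectors} with $G=GL_m(\C)$. Fix a time $s_0$, and put
$$\kappa=\ell^{-2},\qquad r=k\ell^5,\qquad T=T_\kappa(s_0),\qquad\Gamma=\langle T\rangle.$$
Since $k$ is large, $T^{O(\ell)}\subset T_{1/4}(s_0)$. The simple random walk on the free group of rank two has spectral radius $\sqrt3/2$, so one of two free generators must move $u_{s_0}$ by more than $1/2$. Thus $\Gamma$ is virtually solvable, by Theorem \ref{tits}. After a change of basis, it has an upper triangular normal subgroup $\Gamma_0$ of index at most $\iota=\iota(m)$. Define
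$$E=\{g\in\Gamma_0:g^a\in T\text{ for all }|a|\le r\}.$$

\begin{proposition}\label{sol}
There is a normal subgroup $F$ of $\Gamma$, contained in $\Gamma_0$, such that
\begin{itemize}
\item[(i)] $F$ embeds in $(\C^\times)^m\times U$;
\item[(ii)] $[\langle E\rangle:\langle E\rangle\cap F]\le k^{m^2}$.
\end{itemize}
Moreover,
\begin{itemize}
\item[(iii)] $|E^M|\le(kM)^{O(k)}$ for all $M\ge1$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Gamma_0'\subset U$ be the commutator subgroup of $\Gamma_0$. Let $\fn$ be the complex Lie algebra generated by $\log\Gamma_0'$, of dimension $d\le m^2/2$. It is invariant under $\Ad\Gamma$. The action of $\Gamma_0$ on $\fn$ is upper triangular in a suitable basis, with diagonal characters $\chi_1,\dots,\chi_d$. Set $F=\bigcap_j\ker\chi_j$, with $F=\Gamma_0$ if $d=0$. This is the set of elements of $\Gamma_0$ acting unipotently on $\fn$, so it is normal in $\Gamma$.

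\smallskip
(i) The Zariski closure $\bar F$ is triangular, acts unipotently on $\fn$, and has all its commutators in $\exp\fn$. A semisimple $x\in\bar F$ therefore centralizes $\fn$. For $g\in\bar F$ we have $gxg^{-1}=vx$, where $v\in\exp\fn$ is unipotent and commutes with $x$. Uniqueness of the Jordan decomposition gives $v=1$. So the semisimple elements of $\bar F$ are central, and taking the unipotent part is a homomorphism on $\bar F$. The diagonal and the unipotent part together give the embedding.

\smallskip
(ii) Put $S=T^{10m^2\ell}\cap\Gamma_0'$. By Lemmas \ref{dep} and \ref{lie},
\begin{equation}\label{LS}
L(S)\text{ lies in a $k$-progression.}
\end{equation}
The set $B=T^{2\iota}\cap\Gamma_0$ generates $\Gamma_0$. Let $\fn_i$ be the complex Lie algebra generated by the elements $\log(\gamma[a,b]\gamma^{-1})$ with $a,b\in B$ and $\gamma\in B^i$. Then $\fn_i=\fn_{i+1}$ for some $i\le d$. For this $i$, the group $\exp\fn_i$ is normalized by $\Gamma_0$, so it contains $\Gamma_0'$ and $\fn_i=\fn$. Hence $\fn$ has a basis $z_1,\dots,z_d$ contained in $L(T^{O(1)}\cap\Gamma_0')$.

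Fix $\chi=\chi_j$. If $g\in T^{3\ell}\cap\Gamma_0$, then each $\Ad(g)z_i$ lies in $L(S)$, and $\chi(g)$ is a fixed linear function of these $d$ vectors. So \eqref{LS} gives
\begin{equation}\label{chi}
\chi(T^{3\ell}\cap\Gamma_0)\text{ lies in a $k$-progression in }\C.
\end{equation}
Let $g\in E$ and $\lambda=\chi(g)$. The powers $1,\lambda,\dots,\lambda^r$ lie in this progression. Thus $\lambda$ is algebraic of degree $O(k)$, and $\log|\Sigma_r(\lambda)|=O(k\ell)$. If $\lambda$ were not a root of unity, Theorem \ref{bv} would give $\log|\Sigma_r(\lambda)|\ge ck\ell^2$. So $\lambda$ is a root of unity, and its order is $O(k\log\log k)\le r$. In particular $\langle\lambda\rangle\subset\chi(T\cap\langle E\rangle)$.

Now choose elements of $\chi(E)$ one at a time, each outside the group generated by the previous ones. After $i$ choices this group is finite cyclic, has order at least $2^i$, and lies in $\chi(T^i\cap\langle E\rangle)$. If $i\le3\ell$, then by \eqref{chi} it spans a cyclotomic field of degree $O(k)$, so its order is at most $k^2$. The process therefore stops with $i\le2\ell$. We conclude that
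\begin{equation}\label{roots}
|\chi(\langle E\rangle)|\le k^2,\qquad\chi(\langle E\rangle)=\chi(E_1),\quad\text{where }E_1=T^{2\ell}\cap\langle E\rangle.
\end{equation}
The first assertion, applied to $\chi_1,\dots,\chi_d$, proves (ii).

\smallskip
(iii) Let $\CC_M$ be the set of products of at most $M$ elements $\gamma[a,b]\gamma^{-1}$ with $a,b\in E$ and $\gamma\in E^M$. We first show that
\begin{equation}\label{CM}
|\CC_M|\le(kM)^{O(k)}.
\end{equation}
We may assume $d\ge1$. Let $\gamma$ be a word of length $M\ge4d$ in $E_1$. Split it as $\gamma_1\cdots\gamma_d$ into pieces of length at least $\lfloor M/d\rfloor$. By \eqref{roots}, there are $g_j\in E_1$ with $\chi_j(g_j)=\chi_j(\gamma_j)$. On $\fn$ we then have
$$(\Ad\gamma_1-\Ad g_1)\cdots(\Ad\gamma_d-\Ad g_d)=0,$$
because the $j$-th factor is upper triangular with zero $j$-th diagonal entry. This expresses $\Ad\gamma$ as a signed sum of fewer than $2^d$ operators $\Ad\gamma'$, where $\gamma'$ is a word in $E_1$ of length at most $(1-\frac1{2d})M$. After $O(\log M)$ rounds, $\Ad\gamma$ is a signed sum of $M^{O(1)}$ operators $\Ad\gamma'$ with $\gamma'\in E_1^{4d}\subset T^{8d\ell}$.

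Since $E\subset E_1$, the logarithm of each element $\gamma[a,b]\gamma^{-1}$ above is thus a sum of $M^{O(1)}$ elements of $\log S$. By \eqref{bch}, $\beta\cdot\log\CC_M\subset M^{O(1)}L(S)$ for $M\ge2$. Now \eqref{CM} follows from \eqref{LS}.

Reordering a word of length $M$ in $E$ multiplies its value on the left by an element of $\CC_{M^2}$. Take a maximal list $y_1,\dots,y_q\in E$ such that $y_1^{\eps_1}\cdots y_q^{\eps_q}\notin\CC_{k^3}$ for every non-zero $(\eps_i)\in\{0,\pm1\}^q$. Sorting the letters in a relation supplied by Lemma \ref{dep} shows that $q<100k$.

By maximality, each element of $E$ is the product, in some order, of an element of $\CC_{k^3}$ and a word in the $y_i^{\pm1}$ that uses each index at most once. Substitute these expressions into a word of length $M$, move the commutators to the left, and sort the remaining letters. We obtain
$$E^M\subset\CC_{M'}\{y_1^{a_1}\cdots y_q^{a_q}:|a_i|\le M\},\qquad M'=(kM)^{O(1)}.$$
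Together with \eqref{CM}, this proves (iii).
\end{proof}

\section{Growth over finite fields}\label{sec:finite}

Over a finite field every matrix group is virtually solvable, and the Tits alternative says nothing. We use the following theorem of Eberhard, Murphy, Pyber and Szab\'o instead.

\begin{theorem}[{\cite[Theorem 1.2]{EMPS}}]\label{emps}
Let $A\subset GL_m(\F)$ be finite and symmetric, with $|A^3|\le K|A|$ and $K\ge2$. Then there are subgroups $H\trianglelefteq\Lambda\trianglelefteq\langle A\rangle$ such that $A$ is covered by $K^{O_m(1)}$ cosets of $\Lambda$, the group $\Lambda/H$ is nilpotent, and $H\subset A^{O_m(1)}$.
\end{theorem}

We also use that a finite subgroup of $GL_m(\F)$ has $O(1)$ non-abelian composition factors $S$, and that each has $|\mathrm{Out}(S)|=O(\log|S|)$. Indeed, by Larsen and Pink \cite{LP}, a normal subgroup of bounded index is an extension of a solvable group by a direct product of simple groups of Lie type. Each of these simple groups has order divisible by a prime $q\le5$ other than the characteristic. Sylow $q$-subgroups are monomial over $\bar\F$, so their elementary abelian sections have bounded rank. This bounds the number of factors.

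\begin{proposition}\label{persist}
There is an integer $C=C(m)$ with the following property. If $\F$ is finite and $T\subset GL_m(\F)$ is symmetric with $|T^{k^C}|\le e^{3k}$, then $|T^M|\le M^{k^C}$ for all $M\ge2$.
\end{proposition}

\begin{proof}
Let $G=\langle T\rangle$, and let $p$ be the characteristic. Call an element \emph{short} if it lies in $T^{k^{O(1)}}$. We choose $C$ at the end, larger than all the exponents that occur. Thus there are at most $e^{3k}<2^{5k}$ short elements. We begin with two observations.

(a) Suppose that $N\trianglelefteq G$ and $G=T^qN$ with $q=k^{O(1)}$. Then $T'=T^{2q+1}\cap N$ generates $N$, and $T^M\subset(T')^MT^q$. So we may replace $(G,T)$ by $(N,T')$, a bounded number of times.

(b) There is a symmetric $Y\subset T$ with $|Y|\le10k$ and $T\subset Y^{10k}$. Indeed, a maximal list in $T$ with distinct ordered subproducts has fewer than $5k$ members. Every element of $T$ is a quotient of two of these subproducts.

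\smallskip
{\it Step 1: reduction to triangular groups.} Suppose that $G$ has a non-abelian chief factor $L$, and let $N$ be its centralizer. We identify $L$ with the unique minimal normal subgroup of $G/N\le\mathrm{Aut}(L)$. We claim that (a) applies to $N$. This is clear if $|G/N|\le k$.

Otherwise, $v(q)=\log|T^qN/N|$ lies between $\log k$ and $3k$ for $k\le q\le k^C$. Fix a small $\eps=\eps(m)>0$. Then $v(3q)\le(1+\eps)v(q)$ for some $q=3^ik\le k^{O(1)}$. Apply Theorem \ref{emps} to $A=T^qN$ with $K=e^{\eps v(q)}$. The set $A$ is covered by at most $e^{v(q)/2}$ cosets of $\Lambda$, so $\Lambda\not\le N$. Hence the image of $\Lambda$ in $G/N$ contains $L$. Since $L$ is perfect, the image of $H$ contains $L$ too.

So every element of $L$ has a short representative, and $|L|\le e^{3k}$. By the facts recalled above, $[G/N:L]\le|\mathrm{Out}(L)|\le k^{O(1)}$. The claim follows.

The group $N$ has fewer non-abelian composition factors than $G$. After boundedly many replacements, $G$ is solvable. By Theorem \ref{malcev} and (a), we may then assume that $G$ is upper triangular, after a finite extension of $\F$.

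\smallskip
{\it Step 2: the commutator subgroup.} We use an argument going back to Milnor \cite{Mi}. Build a list $h_1,h_2,\dots$ for as long as possible, subject to two rules. Each $h_i$ lies outside $\langle h_1,\dots,h_{i-1}\rangle$. Each $h_i$ is a commutator of two elements of $T$, or a conjugate of an earlier $h_j$ by an element of $T$.

Then $h_i\in T^{2i+2}$, and the ordered subproducts of the list are distinct. So the list ends with fewer than $5k$ members, and at that point it generates $G'=[G,G]$. Consequently, each of the fewer than $m$ lower central factors of $G'$ is generated by the images of $k^{O(1)}$ short elements.

The exponent of $G'$ divides $p^m$. If $\log p\le k^4$, it follows that $\log|G'|\le k^{O(1)}$. By (b), the image of $T^M$ in $G/G'$ has at most $(10kM+1)^{10k}$ elements, and we are done.

\smallskip
{\it Step 3: large characteristic.} Assume $\log p>k^4$. Then $p>m$, so each lower central factor $W$ of $G'$ is an $\F_p$-vector space, on which $G/G'$ acts. Let $\chi:G\to\bar\F_p^\times$ be a composition factor of $W\otimes\bar\F_p$. As $G/G'$ is abelian, there is a non-zero additive map $\phi:W\to\bar\F_p$ with $\phi(gzg^{-1})=\chi(g)\phi(z)$. Some $z$ with a short representative has $\phi(z)\ne0$.

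Let $g$ be short and $\lambda=\chi(g)$. Applying $\phi$ to the subproducts of the $g^azg^{-a}$, $0\le a<k^2$, gives $|\Sigma_{k^2}(\lambda)|\le e^{3k}$. We lift $\lambda$ to characteristic zero, in the manner of Konyagin \cite{Ko}. By the pigeonhole principle, $\lambda$ is a root of a non-zero polynomial of degree less than $5k$ with coefficients in $\{0,\pm1\}$. Let $f\in\Z[x]$ be a monic irreducible factor of this polynomial that vanishes at $\lambda$. Its complex roots are non-zero and have modulus less than $2$.

Suppose that a polynomial $P$ of degree less than $k^2$, with coefficients in $\{0,\pm1\}$, vanishes at $\lambda$. The resultant of $f$ and $P$ is divisible by $p$ and has absolute value at most $2^{5k^3}<p$. So $f$ divides $P$. It follows that $|\Sigma_{k^2}(\tilde\lambda)|\le e^{3k}$ for a complex root $\tilde\lambda$ of $f$. By Theorem \ref{bv}, $f$ is cyclotomic, and so $\lambda$ has order at most $k^2$.

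We deduce that $|\chi(G)|\le k^2$. Otherwise, at most $2\ell+1$ elements of $\chi(T)$ would generate a cyclic group of order greater than $k^2$. Its generator would be the image of an element of $T^{(2\ell+1)k^2}$, which is short.

By the Jordan--H\"older theorem, each $\chi$ is a Galois conjugate of a ratio of two diagonal entries. So the intersection $F$ of all their kernels has index at most $k^{2m^2}$. An element $x\in F$ of order prime to $p$ acts trivially on every $W$, and hence on the $p$-group $G'$. As in Proposition \ref{sol}(i), $x$ is central. Thus $F$ is the direct product of an abelian group and a unitriangular group. By (a), we may assume $G=F$.

Finally, $T^M\subset Y^{10kM}$ by (b). The abelian component takes at most $(10kM+1)^{10k}$ values. Write the unitriangular component of $y\in Y$ as $1+z_y$. A product of $10kM$ such matrices is an integer combination of the $k^{O(1)}$ monomials of degree less than $m$ in the $z_y$, with coefficients between $0$ and $(10kM)^m$. Hence $|T^M|\le M^{k^{O(1)}}$.
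\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{main}}

Keep $\kappa,r,\iota$ from Section \ref{sec:sol}. Let $\eta$ and $\Delta$ be the largest powers of $2$ with
$$\eta\le\frac{\kappa}{100\iota r},\qquad\Delta^2\le\frac{\kappa\eta}{100\iota}.$$
Then $\eta^{-1}=O(k\ell^7)$, $\Delta^{-2}=O(k\ell^9)$ and $\eta\le\Delta\le\kappa/4$. There are $O(k^2\ell^9)$ $\Delta$-windows, and a single step has at most $1/\alpha$ values. It therefore suffices to show that the product across a $\Delta$-window $[s_0,s_1]$ takes $\exp(O(k\ell^3))$ values. All times below lie in this window. Let $T,\Gamma,\Gamma_0,E,F$ be the objects of Section \ref{sec:sol} at time $s_0$.

Choose $y_t\in D_\Delta(s_0,t)$, with $y_{s_0}=1$. Replace $u_t$ by $u_ty_t^{-1}$ and $X_t$ by $y_{t-1}X_ty_t^{-1}$. This changes neither the windows nor the number of values, and Lemmas \ref{basic} and \ref{lift} remain valid. Now $1\in D_\Delta(s_0,t)$ for all $t$. Hence $D_{\kappa/2}(s,t)\subset T$ for all $s,t$, and all values of the $X_t$ lie in $\Gamma$.

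Since $\kappa/2+50\iota\eta r\le\kappa$, the definition of $E$ gives
\begin{equation}\label{inE}
\gamma T_{50\iota\eta}(s)\gamma^{-1}\cap\Gamma_0\subset E\qquad\text{for }\gamma\in D_{\kappa/4}(s_0,s).
\end{equation}
Let $B=T_{3\delta}(s)$ with $\delta\le\eta$. The group $\langle B\rangle\cap\Gamma_0$ is generated by $B^{2\iota}\cap\Gamma_0$, which lies in $E$ by \eqref{inE} with $\gamma=1$. So Proposition \ref{sol}(ii) gives
\begin{equation}\label{index}
[\langle B\rangle:\langle B\rangle\cap F]\le w:=\iota k^{m^2}.
\end{equation}

Fix arbitrary values $x_t$ of the $X_t$, and put $\pi_t=x_{s_0+1}\cdots x_t$. We build two auxiliary paths in $\Gamma$, one congruent to $(\pi_t)$ modulo $\Gamma_0$ and one congruent to it modulo $F$. They will bring $\pi_{s_1}$ into the form required by Proposition \ref{count}.

\smallskip
{\it The first path.} Put $\gamma_{s_0}=1$. If $t>s_0$ starts an $\eta$-window, put $\gamma_t=\gamma_{t-1}x_t$. Otherwise let $s$ be the start of the $\eta$-window of $t$, and use Lemma \ref{lift} with $H=\Gamma_0$ to choose
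$$\gamma_t\in\gamma_sD_{3\iota\eta}(s,t),\qquad\gamma_t\equiv\pi_t\pmod{\Gamma_0}.$$
There are at most $\Delta^2/\eta^2$ $\eta$-windows. By Cauchy--Schwarz, the sum of $(\theta_t-\theta_{t-1})^{1/2}$ over their starts $t>s_0$ is at most $\Delta^2/\eta$. Since $(3\iota+1)\Delta^2/\eta\le\kappa/4$, we get
\begin{equation}\label{gamma}
\gamma_t\in D_{\kappa/4}(s_0,t)\qquad\text{for all }t.
\end{equation}

\smallskip
{\it The second path.} Let $N_0$ be the least power of $2$ that is at least $100w/\eta$, so $N_0=k^{O(1)}$. Put $N_j=N_0^{2^j}$ and $\delta_j=N_j^{-2}$. Let $j_*=O(\ell)$ be minimal with $N_{j_*}\ge e^{k^2}$.

Define the \emph{level} of $t>s_0$ to be the largest $j\in\{0,\dots,j_*\}$ such that $t-1$ and $t$ lie in one $\delta_j$-window. If there is no such $j$, the level is $-1$. For $0\le j<j_*$, a time of level $j$ starts a $\delta_{j+1}$-window. So there are at most $\delta_{j+1}^{-2}=N_j^8$ such times.

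Put $p_{s_0}=1$. If $t$ has level $-1$, put $p_t=p_{t-1}x_t$. If $t$ has level $j\ge0$, let $t^*<t$ be the start of its $\delta_j$-window. By \eqref{index} and Lemma \ref{lift}, we can choose
$$p_t\in p_{t^*}D_{3w\delta_j}(t^*,t),\qquad p_t\equiv\pi_t\pmod F.$$
Suppose that $t$ lies in a $\delta_j$-window with start $s$. The chain $t,t^*,t^{**},\dots$ stays in this window until it reaches $s$. Before that, its levels are at least $j$ and strictly decrease. Since $\sum_{i\ge j}\delta_i\le2\delta_j$, we obtain
\begin{equation}\label{chain}
p_s^{-1}p_t\in D_{6w\delta_j}(s,t).
\end{equation}

\smallskip
{\it Comparing the paths.} Put $e_t=p_t\gamma_t^{-1}\in\Gamma_0$. We claim that
\begin{equation}\label{et}
e_t\in E^{M_1}\quad\text{for all }t,\qquad\text{where }M_1=2N_0^4=k^{O(1)}.
\end{equation}
Suppose that $t,t'$ lie in an $\eta$-window with start $s$, and that $p_t^{-1}p_{t'}\in D_\eta(t,t')$. Then, by \eqref{inE} and \eqref{gamma},
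$$e_t^{-1}e_{t'}=\gamma_t(p_t^{-1}p_{t'})\gamma_{t'}^{-1}\in\gamma_sT_{7\iota\eta}(s)\gamma_s^{-1}\cap\Gamma_0\subset E.$$
By \eqref{chain}, this applies when $t$ is the start of the $\delta_0$-window of $t'$. It also applies when $t'=t+1$ starts a $\delta_0$-window but not an $\eta$-window. If $t'$ starts an $\eta$-window, then both paths are multiplied by $x_{t'}$, so $e_{t'}=e_{t'-1}$. There are at most $N_0^4$ $\delta_0$-windows, and \eqref{et} follows.

\smallskip
{\it Counting.} Put $f_t=p_{t-1}x_tp_t^{-1}\in F$. Then
$$\pi_{s_1}=f_{s_0+1}\cdots f_{s_1}\,p_{s_1}.$$
If $t$ has level $-1$, then $f_t=1$. Suppose that $t$ has level $j\ge0$, and let $s=t^*$. Applying \eqref{chain} to $t-1$ and $t$ gives $f_t\in p_sT_{13w\delta_j}(s)p_s^{-1}$. Since $13w\delta_jN_j\le\eta$, for $|a|\le N_j$ we have
$$f_t^a\in e_s\big(\gamma_sT_\eta(s)\gamma_s^{-1}\cap\Gamma_0\big)e_s^{-1}\subset E^{2M_1+1}.$$

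The set $S=E^{2M_1+1}\cap F$ does not depend on the values $x_t$. By Proposition \ref{sol}(iii), $|S^M|\le(kM)^{O(k)}$ for all $M$, and in particular $|S|\le N_{j_*}$. In view of Proposition \ref{sol}(i), we may apply Proposition \ref{count}. It leaves $\exp(O(k\ell^3))$ possibilities for $f_{s_0+1}\cdots f_{s_1}$. Finally, $p_{s_1}=e_{s_1}\gamma_{s_1}$ lies in $E^{M_1}T$, which has $\exp(O(k\ell))$ elements. This proves the theorem. \qed

\subsection{Proof of Theorem \ref{fields}}

Consider the ring generated by the entries of all values of the $X_i$. Invert in it the determinants of these values, and one non-zero entry of the difference of each pair of distinct values of $X_1\cdots X_n$. The quotient of this finitely generated ring by a maximal ideal is a finite field. Reduction preserves $\rho_V$ and $R_V$, and the sequence stays $\alpha$-balanced. So we may assume that $\F$ is finite.

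Let $C$ be as in Proposition \ref{persist}, and put $w=\lfloor e^{3k}\rfloor$. Let $\delta$ and $\delta'$ be the largest powers of $2$ with $3\delta k^C\le1$ and $3w\delta'\le\delta$.

For $B=T_{3\delta'}(s')$, Lemma \ref{basic}(ii) gives $|B^w|\le w$. The chain $\{1\}\subset B\subset\dots\subset B^w$ therefore stabilizes, and $|\langle B\rangle|\le w$. By Lemma \ref{lift} with $H=\{1\}$, the product across a $\delta'$-window $[s',t']$ always lies in $D_\delta(s',t')$.

Now consider a $\delta$-window $[s,t]$. The product across it splits into at most $M=2(\delta/\delta')^2=e^{O(k)}$ consecutive pieces $X_{i+1}\cdots X_{i'}$, each a single step or a product across a $\delta'$-window. All values of such a piece lie in $D_\delta(i,i')$. Insert elements $y_i\in D_\delta(s,i)$ between the pieces, as in the proof of Lemma \ref{lift}. This shows that the product lies in $T^My_t$, where $T=T_{3\delta}(s)$.

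Since $T^{k^C}\subset T_1(s)$, Proposition \ref{persist} gives $\log|T^M|=O(k^{C+1})$. There are $k^{O(1)}$ $\delta$-windows, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{blocks}}

If $[s,t]$ is a $\delta$-window and $I=\{s+1,\dots,t\}$, then $G_I\le\langle T_{3\delta}(s)\rangle$ by Lemma \ref{lift}. The remaining indices form $O(k\delta^{-2})$ singletons, for which $G_I$ is cyclic.

If $3\delta N(m)\le1/2$, then $\langle T_{3\delta}(s)\rangle$ is virtually solvable, by Theorem \ref{tits} and the argument in Section \ref{sec:sol}. This gives (i). If $\delta=\eta$, then this group is virtually nilpotent, by Proposition \ref{sol}(i) and \eqref{index} with $s_0=s$. This gives (ii). \qed

\subsection{Proof of Theorem \ref{lehmer}}

Assume Lehmer's conjecture. By \cite[Theorem 4]{BV}, there is $\eps(m)>0$ such that for every finite $S\subset GL_m(\C)$, the rate $\lim_qq^{-1}\log|S^q|$ is either $0$ or greater than $\eps(m)$. By Lemma \ref{basic}(ii) and submultiplicativity, the rate of $T_{3\delta}(s)$ is $O(k\delta)$. It therefore vanishes for a suitable $\delta$ of order $1/k$. A finitely generated linear group of subexponential growth is virtually nilpotent, by the theorems of Tits, Milnor and Wolf. The preceding proof now gives $O(k^3)$ intervals.

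Conversely, let $\lambda$ be an algebraic number with $0<\nu:=\log\CM(\lambda)<\log2$. It is an algebraic integer; let $\lambda_1,\dots,\lambda_d$ be its conjugates. Consider Example 2 with this $\lambda$, and put $r=\lceil(h/\nu)^{1/3}\rceil$. If the walk $(S_i)$ stays in $[-r,r]$, then $\lambda^r\sum_i\pm\lambda^{S_i}$ is an algebraic integer of $\Q(\lambda)$ whose $j$-th conjugate has modulus at most $h\max\{1,|\lambda_j|\}^{2r}$. There are $O_\lambda(h^de^{2r\nu})$ such integers. So, for $h$ large in terms of $\lambda$,
$$\log(1/\rho_V)=O(h/r^2+r\nu)+O_\lambda(\log h)=O\big((h\nu^2)^{1/3}\big),$$
where the last constant is absolute.

The path $S_i=i$ and Theorem \ref{bv} give $\log R_V\ge ch\nu$. Theorem \ref{main} without the logarithm would thus imply $h\nu=O(h\nu^2)$.

Next, whenever $|I|\ge2$, the group $G_I$ contains a non-trivial translation and an affine map with multiplier $\lambda^2$. It is therefore not virtually nilpotent, and $2h$ intervals are needed in Theorem \ref{blocks}(ii). That statement without the logarithm would imply $h=O(h\nu^2)$.

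In either case $\nu$ is bounded below by a positive absolute constant, which is Lehmer's conjecture. \qed

\end{document}
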